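\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[parfill]{parskip}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\pE}{\widetilde{\mathbb E}}
\newcommand{\hE}{\widehat{\mathbb E}}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Tail Certificates via Sum-of-Squares and Clustering of\\
Identical-Covariance Gaussian Mixtures at Optimal Separation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

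\begin{abstract}
Consider a mixture of Gaussians in $\R^d$ whose components share an arbitrary
unknown covariance and have weights at least $w$. We show how to cluster it with
$d^{O(\log 1/w)}$ samples and time when the means are $C\sqrt{\log 1/w}$ apart in
Mahalanobis distance. This proves a conjecture of Buhai and Steurer. The
separation is optimal up to the constant $C$, and the exponent matches a known
statistical query lower bound. The same bounds hold with an $\Omega(w^{1+\eta})$
fraction of adversarial outliers, for any fixed $\eta>0$. With separation
$C\log 1/w$ and time $d^{O(\log^2 1/w)}$, we tolerate the optimal $\Omega(w)$
fraction.

The best previous guarantee, due to Anderson, Bafna, Buhai, Kothari and Steurer,
assumes separation doubly exponential in $1/w$ and takes time
$f(1/w)\,d^{O(\log^2 1/w)}$ for a quadruply exponential $f$. Our main tool is a
sum-of-squares proof of logarithmic degree that a Gaussian tail cannot end
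abruptly. It bounds the component variance in a direction before any clustering
is known.
\end{abstract}

\section{Introduction}

We study the problem of clustering a sample from a Gaussian mixture
$\sum_{c\le k}w_cN(\mu_c,\Sigma)$ on $\R^d$. The means, the weights and the common
covariance $\Sigma\succ0$ are unknown, and the task is to group the points by the
component that produced them. Two parameters govern the difficulty: a lower bound
$w\le\min_c w_c$ on the weights, and the separation
\[
  \Delta=\min_{c\ne c'}\|\Sigma^{-1/2}(\mu_c-\mu_{c'})\|.
\]

The case $\Sigma=I_d$ is well understood. Following \cite{Das99,VW04}, the works
\cite{HL18,KSS18,DKS18} reached the optimal separation $O(\sqrt{\log k})$ for
uniform weights in quasi-polynomial time, and Liu and Li \cite{LL22} came close to
it in polynomial time. An unknown covariance is much harder to handle. The clustering
algorithms for general covariances \cite{BK20,DHKK20,IK22} have an exponent of $d$
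that grows polynomially with $k$. The \emph{parallel pancakes} of Diakonikolas,
Kane and Stewart \cite{DKS17} show that statistical query algorithms need cost
$d^{\Omega(k)}$ even when the covariances are identical.

\paragraph{A quasi-polynomial algorithm at the right separation?}
The hard instances of \cite{DKS17} have exponentially small weights. Buhai and
Steurer \cite{BS23} showed that this is essential: $O(\log 1/w)$ moments
distinguish a well-separated mixture from a single Gaussian. They conjectured that
one can also cluster at this cost. Precisely, suppose that any two components
have overlap (one minus total variation distance) at most $w^C$ for a large
constant $C$. The conjecture asks for an algorithm that takes
$n\ge d^{O(\log 1/w)}$ samples, runs in time $n^{O(1)}$, and misplaces at most a
$w^{10}$ fraction of them. They gave quasi-polynomial algorithms for collinear
means and for means in a ball of polylogarithmic radius. In general they obtained
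a bipartition that separates some two components.

Anderson, Bafna, Buhai, Kothari and Steurer \cite[Theorems 1.2 and 6.2]{ABBKS24}
obtained a full clustering for arbitrary means, through a new dimension reduction
method. Their running time is $f(1/w)\,d^{O(\log^2 1/w)}$, where $f$ is a tower of
four exponentials. Their guarantee holds once $\Delta$ and the inverse of the
outlier fraction exceed $\exp\exp\tilde O(w^{-2})$.

\paragraph{Our results}
We prove the conjecture in an outlier-robust form. A sample is
\emph{$\eps$-corrupted} if an adversary has inspected it and replaced at most an
$\eps$ fraction of its points.

\begin{theorem}[Main theorem, see Theorem~\ref{thm:main} for full version]
\label{thm:intro}
There are absolute constants $c_0,C>0$ with the following property. Let $d\ge2$
and $0<\eps\le c_0w$, and put
\[
  \Lambda=\frac{\ln^2(1/\eps)}{\ln(w/\eps)} .
\]
Suppose $\Delta\ge C\sqrt\Lambda$. Given $w$, $\eps$ and an $\eps$-corrupted sample
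of size $n\ge d^{C\Lambda}$, an algorithm running in time $n^{O(1)}$ outputs, with
probability at least $1-\eps$, a partition into $k$ clusters that misplaces at most
$\eps^{10}n$ of the uncorrupted points.
\end{theorem}

The parameter $\eps$ is only an upper bound on the outlier fraction, so we are free
to choose it. For $w\le1/2$ and $0<\eta\le1$, the choice $\eps=c_0w^{1+\eta}$ gives
$\Lambda=O(\eta^{-1}\log1/w)$, and the choice $\eps=c_0w$ gives
$\Lambda=O(\log^21/w)$.

\begin{corollary}\label{cor:intro}
Let $w\le 1/2$ and $0<\eta\le1$. All but a $w^{10}$ fraction of the uncorrupted
points can be clustered correctly in each of the following regimes.
\begin{enumerate}
\item Outlier fraction at most $c_0w^{1+\eta}$, separation
$O(\sqrt{\eta^{-1}\log1/w})$, and $d^{O(\eta^{-1}\log 1/w)}$ samples and time.
\item Outlier fraction at most $c_0w$, separation $O(\log1/w)$, and
$d^{O(\log^21/w)}$ samples and time.
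\end{enumerate}
\end{corollary}

Two components at distance $\Delta$ have overlap $e^{-O(1+\Delta^2)}$ or more. Hence
overlap at most $w^C$ forces $\Delta^2=\Omega(C\log1/w)$ for large $C$, and
Theorem~\ref{thm:intro} with $\eps=c_0w^2$ proves the conjecture of \cite{BS23}.

\begin{center}\small
\begin{tabular}{llll}
\toprule
 & Separation & Outlier fraction & Time\\
\midrule
\cite{BS23}, collinear means & $O(\sqrt{\log1/w})$ & $0$ & $(d/w)^{O(\log^21/w)}$\\
\cite{ABBKS24} & $\exp\exp\tilde O(w^{-2})$ & $1/\exp\exp\tilde O(w^{-2})$
  & $f(1/w)\,d^{O(\log^21/w)}$\\
This paper & $O(\sqrt{\log1/w})$ & $\Omega(w^{1.01})$ & $d^{O(\log1/w)}$\\
This paper & $O(\log1/w)$ & $\Omega(w)$ & $d^{O(\log^21/w)}$\\
\bottomrule
\end{tabular}
\end{center}

The error bound of \cite{ABBKS24} improves like $\Delta^{-\Omega(1/k)}$ as the
separation grows. A routine refinement (Appendix~\ref{app:refine}) brings our error
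on uncorrupted points down to $e^{-\Omega(\Delta^2)}+n^{-1/4}$.

\begin{remark}[Optimality and scope]
By the overlap bound above, error $w^{10}$ requires
$\Delta=\Omega(\sqrt{\log1/w})$ even when the parameters are known. Diakonikolas,
Kane, Karmalkar, Lee and Pittas \cite{DKKLP25} proved a $d^{\Omega(\log k)}$
statistical query lower bound for distinguishing a uniform mixture from a Gaussian,
which matches our exponent. An outlier fraction of $2w$ is enough to erase a
component. We do not obtain the separation and running time of the first regime
together with the outlier fraction of the second. We also do not address the other
main theorem of \cite{ABBKS24}, which concerns centered mixtures.
\end{remark}

\paragraph{Our key idea: read the variance off the tail}
Project the mixture on a direction $v$. The rightmost component has weight at least
$w$, so the projection ends in a cliff: a mass of order $w$, followed by almost
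nothing. The width of the cliff is proportional to $(v^\top\Sigma v)^{1/2}$, however
the other means are arranged. We write constraints that say ``$v$ has a narrow
cliff'' and prove in degree $O(\Lambda)$ that they force $v^\top\Sigma v$ to be
small. Since the covariance is shared, the bound holds for all components at once.

\paragraph{Ideas from earlier work}
The insight that a lower bound on the weights prevents a mixture from imitating
Gaussian tails is due to \cite{BS23}, where it is expressed through ratios of
moments. Our certificate is a one-sided relative of certifiable anti-concentration
\cite{KKK19,RY20}. Steurer and Tiegel \cite{ST21} earlier reduced the degree of
sum-of-squares programs to reach running time polynomial in the sample size. Our
last step adapts the filter of \cite{DKKLMS19}, applied to differences of pairs as
in \cite{DKKPP22}. The new ingredients are the constraint system and its analysis
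in Section~\ref{sec:cert}.

\section{Technical Overview}

In this section we take $\eps\approx w^2$, and write $\ell=\ln(1/\eps)$ and
$\sigma(v)^2=v^\top\Sigma v$.

\paragraph{The variance bottleneck}
A large value of $|\ip{v,x-x'}|$ shows that $x$ and $x'$ come from different
components only if we have an upper bound on $\sigma(v)$. The obvious witness for
such a bound is a thin slab holding a $w$ fraction of the points. To use it, one
must certify that a Gaussian has no such slab, and the known certificates have
degree polynomial in $1/w$. The algorithm of \cite{ABBKS24} instead searches a
low-dimensional subspace, splits the sample and recurses. Each of the up to $k$
splits raises the error to a power smaller than one, which is why it needs such a large
separation.

\paragraph{Cliffs in place of slabs}
We place the slab at the end of the distribution. Our program chooses a direction
$v$, marks a $w/4$ fraction of the points as \emph{anchors}, and discards an
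$O(\eps)$ fraction. It requires that no two remaining points lie far apart and
nearly symmetrically about an anchor. When $\sigma(v)\ll\ell^{-1/2}$, anchors near
the right end of the projection satisfy this requirement.

For the converse, look inside one component and measure distances in units of
$\sigma(v)$. Suppose there are anchors near position $m$, and that $\xi\sigma(v)$
is large. Then the points near $m+\xi$ or those near $m-\xi$ must be discarded.
Only positions $|m|=O(\sqrt\ell)$ matter, and there a shift by $\xi$ changes the
Gaussian density by a factor $e^{O(\xi\sqrt\ell)}$. If $\xi$ is a small multiple of
$\sqrt\ell$, this factor is far below $w/\eps$, and the discarded mass exceeds its
budget. So $\sigma(v)=O(\ell^{-1/2})$, matching the feasible range up to a constant.

\paragraph{A low-degree proof}
This argument only needs to resolve positions at a constant scale on a range of
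length $O(\sqrt\ell)$. Polynomials of degree $O(\ell)$ can do that with accuracy
$\eps^{O(1)}$. The constraints involve only differences of samples, so the means
cancel within a component and we need no bound on their diameter. The proof has
degree three in the anchor and discard variables, so the relaxation has size
polynomial in $n$.

\paragraph{From certificates to clusters}
We start with the complete graph on the samples and repeatedly lower the weight of
pairs that are far apart according to some solution of the relaxation. The variance
bound ensures that we remove little weight inside components. Each separating
direction is itself a solution, so in the end little weight remains between
components. There is no recursion.

\section{Preliminaries}

As in \cite{ABBKS24}, we do not track numerical precision. We use real arithmetic
and regard a semidefinite program as solvable in time polynomial in its size.

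\subsection{Model and Parameters}

The clean samples are $x_i=\mu_{c(i)}+\Sigma^{1/2}g_i$ for $i\in[n]$, where the
labels $c(i)$ and the vectors $g_i\sim N(0,I_d)$ are independent. Let
$S_c=\{i:c(i)=c\}$. The input is $y_1,\dots,y_n$, with $y_i=x_i$ for all $i$ in a
set $G$ of size at least $(1-\eps)n$. We write $\E_{i\in S_c}$ for the average over
$S_c$.

The algorithm uses the data only through the linear forms $\ip{v,y_i}$ in an
indeterminate $v$. These are unchanged when $y_i$ is replaced by $\Sigma^{-1/2}y_i$
and $v$ by $\Sigma^{1/2}v$. \emph{In the analysis we therefore assume $\Sigma=I_d$.}

We make no attempt to optimize constants. Put $\ell=\ln(1/\eps)$ and
$\rho=\ln(w/\eps)$, so that $\Lambda=\ell^2/\rho\ge\ell\ge\rho$. We assume throughout
that $\rho\ge600$. In particular $k\le1/\eps$ and $10^6\ell\le1/\eps$. Set
\[
 L=4\sqrt\ell,\qquad \xi=\frac{\rho}{24\sqrt\ell},\qquad
 \tau^2=\frac{\rho}{10^4\ell},\qquad
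 t=\lceil4\cdot10^4\ell/\tau^2\rceil,\qquad T=3t+1 .
\]
Then $T=O(\Lambda)$, and direct substitution gives
\begin{equation}\label{eq:params}
 3L\xi=\rho/2,\qquad \ell^{-1/2}\le\xi\le L,\qquad
 \eps\le\tau^2\le10^{-4}\min\{1,\xi^2\},\qquad \tau^4L^2\le10^{-4}\xi^2 .
\end{equation}
Finally, let $\sigma_0=(18\rho)^{-1/2}$ and $\sigma_1=5/\xi$, so that
$\sigma_1^2/\sigma_0^2=259200\,\ell/\rho$.

\subsection{Sums of Squares and Gaussian Polynomials}

A nonnegative polynomial is a sum of squares if it is univariate, quadratic, or a
homogeneous polynomial in two variables. We write $\|\cdot\|_p$ for the $L^p$ norm
under the standard Gaussian measure. For $z\sim N(0,1)$ and an integer $s\ge1$ we
have $\E z^{2s}=(2s-1)!!\le s^s$.

\begin{fact}[Hypercontractivity, see {\cite[Chapters 9 and 11]{OD14}}]\label{fact:hyper}
Every polynomial $P$ on $\R^d$ of degree at most $T$ satisfies
$\|P\|_4\le3^{T/2}\|P\|_2$.
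\end{fact}

\subsection{Regular Samples}

For $c\ne c'$ let $\omega_{cc'}=(\mu_c-\mu_{c'})/\|\mu_c-\mu_{c'}\|$. Define
$\theta_{cc'}$ by $\Pr(\ip{\omega_{cc'},x}\ge\theta_{cc'})=w/2$, where $x$ is drawn
from the mixture.

\begin{definition}[Regular sample]
The clean sample is \emph{regular} if the following hold.
\begin{itemize}
\item[(R1)] $|S_c|\ge0.9\,wn$ for every $c$.
\item[(R2)] $\frac34\|P\|_2^2\le\E_{i\in S_c}P(g_i)^2\le\frac54\|P\|_2^2$ for every
$c$ and every polynomial $P$ on $\R^d$ of degree at most $T$.
\item[(R3)] For all $c\ne c'$, at least $wn/3$ indices $i$ have
$\ip{\omega_{cc'},x_i}\ge\theta_{cc'}$, and at most $\eps n$ have
$\ip{\omega_{cc'},x_i}>\theta_{cc'}+\sqrt{2\rho}$.
\end{itemize}
\end{definition}

\begin{lemma}[Samples are regular]\label{lem:regular}
If $n\ge n_0:=(3d+3)^{2T}\eps^{-6}$, then the clean sample is regular with
probability at least $1-\eps$.
\end{lemma}

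\begin{proof}
Fix $\omega=\omega_{cc'}$ and $\theta=\theta_{cc'}$. Every component places mass at
least $w/2$ to the right of its projected mean, so no projected mean exceeds
$\theta$. The standard normal tail satisfies
$\bar\Phi(z+s)\le e^{-s^2/2}\bar\Phi(z)$ for $z,s\ge0$. Applying this to each
component gives
\[
 \Pr\big(\ip{\omega,x}>\theta+\sqrt{2\rho}\big)\le e^{-\rho}w/2=\eps/2 .
\]
So (R1) and (R3) hold if each of at most $3k^2$ empirical frequencies is within
$\eps/2$ of its mean. By Chebyshev's inequality this fails with probability at most
$3k^2/(n\eps^2)\le3\eps^2$.

Now condition on labels that satisfy (R1). Let $(h_\alpha)$ be an orthonormal basis
of the polynomials of degree at most $T$. It has at most $(d+1)^T$ elements. Let $K$
be the matrix with entries $\E_{i\in S_c}h_\alpha(g_i)h_\beta(g_i)$. By
Fact~\ref{fact:hyper}, $\E h_\alpha^2h_\beta^2\le9^T$, so
$\E\|K-I\|_F^2\le(3d+3)^{2T}/|S_c|$. Property (R2) holds for $c$ when
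$\|K-I\|_F\le1/4$. By Markov's inequality it fails for some $c$ with probability at
most $16k\eps^6/(0.9w)\le18\eps^4$.
\end{proof}

The analysis in Sections~\ref{sec:cert} and~\ref{sec:cluster} is deterministic once
the clean sample is regular. It therefore applies to every choice of the adversary.

\section{Certifying Small Variance via SoS}\label{sec:cert}

In this section we construct a relaxation whose solutions all have small component
variance, and which contains every separating direction at a comparable scale. No
separation assumption is used here. The variable $a_i$ marks $i$ as an anchor, and
$b_i$ marks it as discarded.

\begin{definition}[Cliff constraints]
A \emph{selector} is a product of at most three factors, possibly repeated, from
$\{a_i,1-a_i,b_i,1-b_i:i\in[n]\}$. The empty product $1$ is a selector. The system
$\cA$ in the indeterminates $v\in\R^d$ and $a,b\in\R^n$ consists of the
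inequalities $h\ge0$ for the following \emph{generators} $h$:
\begin{itemize}
\item[(A1)] all selectors;
\item[(A2)] $\pm\big(\frac1n\sum_ia_i-\frac w4\big)$ and $2\eps-\frac1n\sum_ib_i$;
\item[(A3)] for all $i,j,j'\in[n]$,
\[
 a_i(1-b_j)(1-b_{j'})\big(1+2\ip{v,y_j+y_{j'}-2y_i}^2-\ip{v,y_j-y_{j'}}^2\big).
\]
\end{itemize}
\end{definition}

\begin{definition}[Pseudo-expectations]
A \emph{pseudo-expectation for $\cA$} is a linear functional $\pE$ on the
polynomials of degree at most $2T$ in $v$ and at most $3$ in $(a,b)$, such that
$\pE1=1$ and $\pE[h\,f(v)^2]\ge0$ for every generator $h$ and polynomial $f$ with
$\deg_v(hf^2)\le2T$.
\end{definition}

These conditions form a semidefinite program with $O(n^3)$ blocks, each of dimension
at most $(d+1)^T$. For $n\ge n_0$ its size is $n^{O(1)}$. Evaluation at a real
solution of $\cA$ is a pseudo-expectation.

\begin{theorem}[Variance certificate]\label{thm:cert}
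If the clean sample is regular, then every pseudo-expectation for $\cA$ satisfies
$\pE\|v\|^{2s}\le\sigma_1^{2s}$ for all integers $1\le s\le T$.
\end{theorem}

\begin{lemma}[Feasibility]\label{lem:feasible}
If the clean sample is regular, then for all $c\ne c'$ the system $\cA$ has a real
solution with $v=\sigma_0\omega_{cc'}$.
\end{lemma}

\begin{proof}
Write $\omega=\omega_{cc'}$ and $\theta=\theta_{cc'}$. By (R3), at least
$(w/3-\eps)n\ge wn/4$ indices $i\in G$ have $\ip{\omega,y_i}\ge\theta$. Give these
indices a common value $a_i\in[0,1]$ with total $wn/4$, and set $a_i=0$ elsewhere.
Set $b_j=1$ if $j\notin G$ or $\ip{\omega,y_j}>\theta+\sqrt{2\rho}$, and $b_j=0$
otherwise. Then (A1) holds, and (A2) holds by (R3).

For (A3), suppose $a_i>0$ and $b_j=b_{j'}=0$. Since $\sigma_0\sqrt{2\rho}=1/3$, both
$\frac13-\ip{v,y_j-y_i}$ and $\frac13-\ip{v,y_{j'}-y_i}$ are nonnegative. Their
difference is at most their sum in absolute value, so
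\[
 \ip{v,y_j-y_{j'}}^2\le\big(\tfrac23-\ip{v,y_j+y_{j'}-2y_i}\big)^2
 \le\tfrac89+2\ip{v,y_j+y_{j'}-2y_i}^2 .\qedhere
\]
\end{proof}

\textbf{Proof outline.} We prove Theorem~\ref{thm:cert} in three steps.
\begin{enumerate}
\item In Section~\ref{sec:sphere} we pass from $v$ to the unit vector $v/\|v\|$
inside the pseudo-expectation.
\item In Section~\ref{sec:bumps} we construct squares of polynomials that localize a
Gaussian near a given point and that form an approximate partition of unity.
\item In Section~\ref{sec:certproof} we test (A3) against these squares and compare
the anchor mass with the discarded mass.
\end{enumerate}

\subsection{Passing to the Unit Sphere}\label{sec:sphere}

Fix a pseudo-expectation $\pE$ for $\cA$. We introduce indeterminates $u\in\R^d$ and
$r\in\R$, which stand for $v/\|v\|$ and $1/\|v\|$. Let $F(u,r,a,b)$ have degree at
most $2T$ in $(u,r)$ and at most $3$ in $(a,b)$. Let $F^{\rm ev}$ be the sum of its
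monomials of even total degree in $(u,r)$, and define
\[
 \hE F=\pE\Big[\|v\|^{2T}F^{\rm ev}\big(v/\|v\|,\,1/\|v\|,\,a,\,b\big)\Big].
\]
The expression in brackets is a polynomial of degree at most $2T$ in $v$, because
$u^\alpha r^j$ becomes $v^\alpha\|v\|^{2T-|\alpha|-j}$ with $|\alpha|+j$ even. Note that
\begin{equation}\label{eq:dictionary}
 \hE1=\pE\|v\|^{2T},\qquad \hE r^2=\pE\|v\|^{2T-2}.
\end{equation}
The \emph{normalized generators} are those in (A1) and (A2), together with
\begin{equation}\label{eq:A3u}
 a_i(1-b_j)(1-b_{j'})\big(r^2+2\ip{u,y_j+y_{j'}-2y_i}^2-\ip{u,y_j-y_{j'}}^2\big).
\end{equation}
We write $F\preceq F'$ if $F'-F$ is, up to a multiple of $\|u\|^2-1$, a sum of terms
$h\,P(u,r)^2$ with $h$ a normalized generator. All terms must have degree at most
$2T$ in $(u,r)$. We call the relation \emph{plain} if only $h=1$ occurs. Subject to
the degree bound, if $F\succeq0$ and $F'\succeq0$ and one of the two relations is
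plain, then $FF'\succeq0$.

\begin{lemma}[Normalization]\label{lem:sphere}
If $F\preceq F'$, then $\hE F\le\hE F'$.
\end{lemma}

\begin{proof}
The polynomial $\|u\|^2-1$ is even and vanishes under the substitution, so $\hE$
vanishes on its multiples. Let $P(u,r)$ have degree at most $s$. Write $P=P_0+P_1$,
where $P_0$ contains the monomials whose degree has the parity of $s$. Then
$(P^2)^{\rm ev}=P_0^2+P_1^2$. After the substitution, $f_0=\|v\|^sP_0$ and
$f_1=\|v\|^{s-1}P_1$ are polynomials in $v$ of degrees at most $s$ and $s-1$. Hence
\[
 \|v\|^{2s}(P^2)^{\rm ev}=f_0^2+\|v\|^2f_1^2
\]
is a sum of squares of degree at most $2s$. Taking $s=T$ gives $\hE[hP^2]\ge0$ for
$h$ in (A1) or (A2). For \eqref{eq:A3u} take $s=T-1$. The remaining factor $\|v\|^2$
turns \eqref{eq:A3u} into the generator (A3).
\end{proof}

Next we remove the corrupted points from the analysis. For $i\notin G$, from now on
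let $a_i$ denote the constant $0$ and $b_i$ the constant $1$. Every selector remains
a selector or becomes $0$. The generator \eqref{eq:A3u} becomes $0$ unless
$i,j,j'\in G$, so we may use it with the clean points $x$ in place of $y$. From (A1)
and (A2) we get, in the new notation,
\begin{equation}\label{eq:budget}
 \frac w4-\eps\preceq\frac1n\sum_ia_i\preceq\frac w4,\qquad
 \frac1n\sum_ib_i\preceq3\eps .
\end{equation}

Let $z_i=\ip{u,g_i}$. The next lemma lets us treat the $z_i$ as standard Gaussians.

\begin{lemma}[Empirical averages]\label{lem:avg}
Suppose (R2) holds, and let $\phi$ be a univariate polynomial of degree at most $T$.
The following relations hold in degree $2\deg\phi$.
\begin{enumerate}
\item $\frac34\|\phi\|_2^2\preceq\E_{i\in S_c}\phi(z_i)^2\preceq\frac54\|\phi\|_2^2$,
and both relations are plain.
\item If $\|\phi\|_2\le\gamma$ with $\gamma>0$, then
$\pm\E_{i\in S_c}a_i\phi(z_i)\preceq2\gamma$ and
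$\pm\E_{i\in S_c}b_i\phi(z_i)\preceq2\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (R2), $\E_iP(g_i)^2-\frac34\|P\|_2^2$ and $\frac54\|P\|_2^2-\E_iP(g_i)^2$ are
positive semidefinite quadratic forms in the coefficients of $P$. Substituting
$P(g)=\phi(\ip{u,g})$ turns them into sums of squares in $u$. For this $P$, the
quantity $\|P\|_2^2$ is a polynomial in $\|u\|^2$ whose value at $\|u\|^2=1$ is
$\|\phi\|_2^2$. This proves the first part. For the second, let $\pi$ be $a_i$ or
$b_i$. The identity
\[
 \frac{\gamma^2+\phi^2}{2\gamma}\mp\pi\phi
 =\pi\,\frac{(\gamma\mp\phi)^2}{2\gamma}+(1-\pi)\,\frac{\gamma^2+\phi^2}{2\gamma}
\]
shows that $\pm\pi\phi(z_i)\preceq(\gamma^2+\phi(z_i)^2)/(2\gamma)$. Average over $i$
and apply the first part.
\end{proof}

\subsection{A Partition of Unity by Squares}\label{sec:bumps}

Let $\nu=N(0,1-\tau^2)$ and $V(z)=\tau^2(1-\tau^2)+\tau^4z^2$.

\begin{lemma}[Polynomial bumps]\label{lem:bumps}
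There are univariate polynomials $p_m$, $|m|\le2L$, of degree at most $t$ and with
coefficients continuous in $m$, such that:
\begin{enumerate}
\item $\big|\|p_m\|_2^2-1\big|\le\eps^2$ and
$\big|\|(z-m)p_m\|_2^2-\tau^2\big|\le\eps^2$;
\item for $J\in\{L,2L\}$, the polynomial $R_J(z)=\int_{-J}^Jp_m(z)^2\,d\nu(m)$
satisfies $\|R_J-1\|_2\le\eps^2$;
\item the polynomial $Q(z)=\int_{-L}^L(z-m)^2p_m(z)^2\,d\nu(m)$ satisfies
$\|Q-V\|_2\le\eps^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f_m$ be the density of $N(m,\tau^2)$ with respect to $N(0,1)$. We approximate
$\sqrt{f_m}$. Put $m^*=m/(1-\tau^2)$ and $H=\tau^{-1/2}e^{m^2/(4(1-\tau^2))}$.
Completing the square gives
\[
 \sqrt{f_m(z)}=H\exp\Big(-\frac{1-\tau^2}{4\tau^2}(z-m^*)^2\Big)
 =H\,\E_\lambda\cos\big(\lambda(z-m^*)\big),\qquad
 \lambda\sim N\Big(0,\frac{1-\tau^2}{2\tau^2}\Big).
\]
For $|m|\le2L$ we have $H\le\tau^{-1/2}e^{32\ell}\le\eps^{-33}$.

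Let $\lambda_0=\sqrt{t/500}$. Define $p_m$ by restricting the expectation to
$|\lambda|\le\lambda_0$ and replacing the cosine by its Taylor polynomial of degree
$t-1$ at $z=0$. Then
\[
 |p_m(z)-\sqrt{f_m(z)}|\le H\Big(2e^{-\lambda_0^2\tau^2}+\frac{|\lambda_0z|^t}{t!}\Big).
\]
We have $\lambda_0^2\tau^2\ge80\ell$. Since $\|z^t\|_8\le(4t)^{t/2}$ and
$t!\ge(t/e)^t$, the second term in parentheses has $L^8$ norm at most
$(2e/\sqrt{500})^t\le e^{-t}\le\eps^{80}$. So $\|p_m-\sqrt{f_m}\|_8\le3\eps^{47}$.
As $\sqrt{f_m}\le H$, also $\|p_m+\sqrt{f_m}\|_8\le3\eps^{-33}$. Moreover
$\|(z-m)^2\|_4\le130\ell$. H\"older's inequality now gives
\begin{equation}\label{eq:approx}
 \|p_m^2-f_m\|_4\le9\eps^{14}\le\eps^3,\qquad
 \|(z-m)^2(p_m^2-f_m)\|_2\le130\ell\eps^3\le\eps^2/2 .
\end{equation}
Part 1 follows, because $\E f_m=1$ and $\E(z-m)^2f_m=\tau^2$.

For the other parts, draw $m\sim\nu$ and then $z\sim N(m,\tau^2)$. Then
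$z\sim N(0,1)$, and the conditional law of $m$ given $z$ is $f_m(z)\,d\nu(m)$. This
law is $N((1-\tau^2)z,\tau^2(1-\tau^2))$. Therefore
\[
 \int f_m(z)\,d\nu(m)=1,\qquad \int(z-m)^2f_m(z)\,d\nu(m)=V(z).
\]
The contributions of $|m|>J$ to these integrals are the conditional expectations,
given $z$, of $\mathbf 1_{|m|>J}$ and $\mathbf 1_{|m|>J}(z-m)^2$. We have
$\Pr(|m|>J)\le2\eps^8$, and $z-m$ is independent of $m$ with fourth moment
$3\tau^4\le1$. By Jensen's inequality both contributions have $L^2$ norm at most
$2\eps^4$. Combining this with \eqref{eq:approx} by the triangle inequality proves
parts 2 and 3.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cert}}\label{sec:certproof}

Fix a component $c$, and write $\E_i$ for $\E_{i\in S_c}$. Put $\alpha_c=\E_ia_i$ and
$\beta_c=\E_ib_i$. Every relation below has degree at most $6t+2=2T$.

\paragraph{One triple}
Let $i,j,j'\in S_c$ and $|m|\le L$. Define
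\[
 \zeta_1=z_i-m,\quad\zeta_2=z_j-(m+\xi),\quad\zeta_3=z_{j'}-(m-\xi),\qquad
 Z=\zeta_1^2+\zeta_2^2+\zeta_3^2 .
\]
The mean $\mu_c$ cancels in the two linear forms of \eqref{eq:A3u}:
\[
 U:=\ip{u,x_j-x_{j'}}=2\xi+\zeta_2-\zeta_3,\qquad
 D:=\ip{u,x_j+x_{j'}-2x_i}=\zeta_2+\zeta_3-2\zeta_1 .
\]
For all real $\zeta$ we have $2\xi^2\le U^2+(\zeta_2-\zeta_3)^2\le U^2+2Z$ and
$D^2\le6Z$. So $U^2-2D^2+14Z-2\xi^2$ is a nonnegative quadratic, and hence a sum of
squares. Multiply it by $\pi=a_i(1-b_j)(1-b_{j'})$ and add \eqref{eq:A3u}. This gives
$2\xi^2\pi\preceq\pi(r^2+14Z)$. The differences
\begin{align*}
 a_i-\pi&=a_ib_j+a_i(1-b_j)b_{j'},\\
 \pi-(a_i-b_j-b_{j'})&=(1-a_i)b_j+(1-a_i)b_{j'}+a_ib_jb_{j'}
\end{align*}
are sums of selectors. Therefore
\begin{equation}\label{eq:triple}
 2\xi^2(a_i-b_j-b_{j'})\preceq a_i(r^2+14Z).
\end{equation}

\paragraph{One location}
For $|m|\le2L$ define the local averages
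\begin{align*}
 M(m)&=\E_i\,p_m(z_i)^2, & M'(m)&=\E_i\,(z_i-m)^2p_m(z_i)^2,\\
 A(m)&=\E_i\,a_ip_m(z_i)^2, & A'(m)&=\E_i\,a_i(z_i-m)^2p_m(z_i)^2,\\
 B(m)&=\E_i\,b_ip_m(z_i)^2 .
\end{align*}
All five are $\succeq0$. Lemmas~\ref{lem:avg} and~\ref{lem:bumps} give the plain
relations
\begin{equation}\label{eq:M}
 \tfrac12\preceq M(m)\preceq2,\qquad 0\preceq M'(m)\preceq2\tau^2 .
\end{equation}
Multiply \eqref{eq:triple} by the square
$p_m(z_i)^2p_{m+\xi}(z_j)^2p_{m-\xi}(z_{j'})^2$, and average over independent
$i,j,j'\in S_c$. A subscript $\pm$ denotes evaluation at $m\pm\xi$, and no subscript
denotes evaluation at $m$. We obtain
\begin{multline*}
 2\xi^2\big(AM_+M_--MB_+M_--MM_+B_-\big)\\
 \preceq r^2AM_+M_-+14\big(A'M_+M_-+AM'_+M_-+AM_+M'_-\big).
\end{multline*}
Bounding one factor at a time by \eqref{eq:M} yields, for every $|m|\le L$,
\begin{equation}\label{eq:local}
 \tfrac12\xi^2A\preceq8\xi^2(B_++B_-)+(4r^2+112\tau^2)A+56A' .
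\end{equation}

\paragraph{One component}
We apply $\hE$ to \eqref{eq:local} and integrate over $m\in[-L,L]$ against $\nu$.
There are three kinds of terms.

First, $\int_{-L}^LA\,d\nu=\E_ia_iR_L(z_i)$. Lemma~\ref{lem:avg} with $\phi=R_L-1$
and $\gamma=\eps^2$ gives
\begin{equation}\label{eq:intA}
 \alpha_c-\eps\preceq\int_{-L}^LA\,d\nu\preceq\alpha_c+\eps .
\end{equation}
This relation may also be multiplied by $r^2$.

Second, the same argument gives $\int_{-2L}^{2L}B\,d\nu\preceq\beta_c+\eps$. For
$|m|\le L$, the density of $\nu$ at $m$ is at most $e^{2L\xi+\xi^2}\le e^{\rho/2}$
times its density at $m\pm\xi$, by \eqref{eq:params}. Since $\hE B(m)\ge0$ for all
$m$,
\begin{equation}\label{eq:intB}
 \int_{-L}^L\hE B(m\pm\xi)\,d\nu(m)\le e^{\rho/2}\,\hE(\beta_c+\eps).
\end{equation}

Third, $\int_{-L}^LA'\,d\nu=\E_ia_iQ(z_i)$. Lemma~\ref{lem:avg} with $\phi=Q-V$ bounds
this by $\tau^2\alpha_c+\tau^4\,\E_ia_iz_i^2+2\eps^2$. Let $s=\lceil\ell\rceil$. The
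univariate polynomial $L^2+L^2(z/L)^{2s}-z^2$ is nonnegative, so
$a_iz_i^2\preceq L^2a_i+L^2(z_i/L)^{2s}$. Also
$\|(z/L)^s\|_2^2\le(s/L^2)^s\le8^{-\ell}\le\eps^2$. Hence
$\E_ia_iz_i^2\preceq L^2(\alpha_c+2\eps^2)$, and \eqref{eq:params} gives
\begin{equation}\label{eq:intA'}
 \int_{-L}^LA'\,d\nu\preceq10^{-3}\xi^2(\alpha_c+\eps).
\end{equation}

We have $112\tau^2+56\cdot10^{-3}\xi^2\le\xi^2/10$. So
\eqref{eq:local}--\eqref{eq:intA'} and Lemma~\ref{lem:sphere} imply
\begin{equation}\label{eq:component}
 \tfrac12\xi^2\,\hE(\alpha_c-\eps)\le16\xi^2e^{\rho/2}\,\hE(\beta_c+\eps)
 +\hE\big[(4r^2+\xi^2/10)(\alpha_c+\eps)\big].
\end{equation}

\paragraph{All components}
Write $\kappa_s=\pE\|v\|^{2s}\ge0$. Average \eqref{eq:component} over $c$ with weights
$|S_c|/n$, and use \eqref{eq:dictionary} and \eqref{eq:budget}:
\[
 \tfrac12\xi^2\Big(\frac w4-2\eps\Big)\kappa_T
 \le64\xi^2e^{\rho/2}\eps\,\kappa_T
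 +\Big(\frac w4+\eps\Big)\Big(4\kappa_{T-1}+\frac{\xi^2}{10}\kappa_T\Big).
\]
Substitute $\eps=we^{-\rho}$ and divide by $w/4$. As $\rho\ge600$, we get
$0.3\,\xi^2\kappa_T\le5\kappa_{T-1}$, and so $\kappa_T\le\sigma_1^2\kappa_{T-1}$.

For $1\le s<T$ and every real $\lambda$ we have
$\pE\big[\|v\|^{2s-2}(\|v\|^2-\lambda)^2\big]\ge0$. This gives
$\kappa_s^2\le\kappa_{s-1}\kappa_{s+1}$. Thus $\kappa_{s+1}\le\sigma_1^2\kappa_s$ implies
$\kappa_s\le\sigma_1^2\kappa_{s-1}$. By downward induction the latter holds for all
$1\le s\le T$. Since $\kappa_0=1$, the theorem follows.\qed

\section{Clustering Mixtures of Identical-Covariance Gaussians}\label{sec:cluster}

\begin{theorem}[Main theorem, full version]\label{thm:main}
Consider a mixture $\sum_{c\le k}w_cN(\mu_c,\Sigma)$ on $\R^d$ with $\Sigma\succ0$ and
all $w_c\ge w$. Let $0<\eps\le e^{-600}w$, and suppose
$\Delta^2\ge5\cdot10^8\Lambda$. Given $w$, $\eps$ and an $\eps$-corrupted sample of size
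$n\ge n_0=(2d)^{O(\Lambda)}$, Algorithm~\ref{alg:main} runs in time $n^{O(1)}$. With
probability at least $1-\eps$ it outputs a partition $\hat S_1,\dots,\hat S_k$ of
$[n]$ such that, after renumbering,
\[
 \big|\{i\in G:i\notin\hat S_{c(i)}\}\big|\le\eps^{10}n .
\]
\end{theorem}

\begin{remark}
The algorithm does not need to know $k$. The theorem also covers the model of
\cite{ABBKS24}, where samples come from a distribution within total variation
distance $\eps^*$ of the mixture. If $\eps^*\le\eps/2$, a coupling shows that such a
sample is $\eps$-corrupted with high probability.
\end{remark}

\subsection{Algorithm}

Set $q=\lceil30\ell\rceil\le T$, $\delta=\eps^{13}$ and $\Theta=(5q\sigma_1^2)^q$. The
separation assumption implies
\begin{equation}\label{eq:sep}
 \Delta^2\ge60q\,\sigma_1^2/\sigma_0^2\ge60q .
\end{equation}
The \emph{scores} of a pseudo-expectation are $s_{ij}=\pE\ip{v,y_i-y_j}^{2q}\ge0$. We
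write $W_i$ for the $i$-th row of a matrix $W$.

\begin{algorithm}[Clustering by filtering pairs]\label{alg:main}\leavevmode
\begin{enumerate}
\item Set $W_{ij}=1$ for all $i,j\in[n]$.
\item While some pseudo-expectation for $\cA$ has
$\sum_{i,j}W_{ij}s_{ij}>\Theta n^2/\delta$: find one, let
$s_{\max}=\max\{s_{ij}:W_{ij}>0\}$, and multiply each nonzero $W_{ij}$ by
$1-s_{ij}/s_{\max}$.
\item Call $i$ a \emph{center} if more than $2\eps n$ indices $j$ have
$\|W_i-W_j\|_1\le4\eps n$. Greedily select a maximal set of centers whose rows have
pairwise $\ell_1$ distance greater than $12\eps n$.
\item Assign each $i\in[n]$ to the selected center whose row is nearest to $W_i$ in
$\ell_1$, and output the resulting partition.
\end{enumerate}
\end{algorithm}

\subsection{Analysis of the Filter}

\begin{lemma}[Filtering result]\label{lem:filter}
Suppose the clean sample is regular and \eqref{eq:sep} holds. After Step~2,
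\[
 \sum_{i,j\in G}\big|W_{ij}-\mathbf 1_{c(i)=c(j)}\big|\le2\delta n^2 .
\]
\end{lemma}

\begin{proof}
We first consider pairs within a component. As in Lemma~\ref{lem:avg}, property
(R2) with $P(g)=\ip{v,g}^q$ shows that
$\frac54q^q\|v\|^{2q}-\E_{i\in S_c}\ip{v,g_i}^{2q}$ is a sum of squares. So is the
nonnegative binary form $2^{2q-1}(X^{2q}+Y^{2q})-(X-Y)^{2q}$. By
Theorem~\ref{thm:cert}, every pseudo-expectation for $\cA$ therefore satisfies
\[
 \sum_{\substack{i,j\in G\\c(i)=c(j)}}s_{ij}
 \le\sum_c\sum_{i,j\in S_c}\pE\ip{v,g_i-g_j}^{2q}
 \le n^2\cdot\tfrac54(4q)^q\sigma_1^{2q}\le\Theta n^2 .
\]
An iteration removes weight at most $\Theta n^2/s_{\max}$ from these pairs, and at
least $\Theta n^2/(\delta s_{\max})$ in total. The total weight starts at $n^2$ and
stays nonnegative. So these pairs lose weight at most $\delta n^2$ over the whole run.

Now fix $c\ne c'$ and let $\omega=\omega_{cc'}$. By Lemma~\ref{lem:feasible} and the
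stopping rule,
\begin{equation}\label{eq:stop}
 \sum_{i,j}W_{ij}\ip{\sigma_0\omega,y_i-y_j}^{2q}\le\Theta n^2/\delta .
\end{equation}
Call $i$ \emph{deviant} if $|\ip{\omega,g_i}|>\Delta/4$. By (R2), Markov's inequality
and \eqref{eq:sep}, the fraction of deviant indices in any component is at most
$\frac54(16q/\Delta^2)^q\le e^{-q}$. If $i\in S_c\cap G$ and $j\in S_{c'}\cap G$ are
not deviant, then $\ip{\omega,y_i-y_j}\ge\Delta/2$. By \eqref{eq:stop} and
\eqref{eq:sep}, the total weight of such pairs is at most
\[
 \frac{n^2}{\delta}\Big(\frac{20q\sigma_1^2}{\sigma_0^2\Delta^2}\Big)^q
 \le\frac{n^2e^{-q}}{\delta}.
\]
Pairs in $S_c\times S_{c'}$ with a deviant endpoint add at most
$2e^{-q}|S_c||S_{c'}|$. Summing over $c\ne c'$, the weight between uncorrupted points
of different components is at most
$(k^2/\delta+2)e^{-q}n^2\le(\eps^{15}+2\eps^{30})n^2\le\delta n^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

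Each iteration of Step~2 solves a semidefinite program of size $n^{O(1)}$ and sets a
new entry of $W$ to zero. There are at most $n^2$ iterations, so the running time is
$n^{O(1)}$.

By Lemma~\ref{lem:regular} we may assume that the clean sample is regular. Call
$i\in G$ \emph{typical} if
$\sum_{j\in G}|W_{ij}-\mathbf 1_{c(i)=c(j)}|\le\eps n$. By Lemma~\ref{lem:filter}, at
most $2\delta n/\eps\le\eps^{10}n$ indices in $G$ are not typical. It suffices to show
that there are exactly $k$ selected centers and that all typical indices are assigned
correctly.

The corrupted columns add at most $\eps n$ to the error of a row. So a typical
$i\in S_c$ has $\|W_i-\mathbf 1_{S_c}\|_1\le2\eps n$. By (R1), distinct vectors
$\mathbf 1_{S_c}$ are at $\ell_1$ distance at least $1.8wn>20\eps n$, and each $S_c$
contains more than $2\eps n$ typical indices. Hence every typical index is a center.
Conversely, at most $2\eps n$ indices in $[n]$ are not typical. So the row of any
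center is within $4\eps n$ of a typical row, and hence within $6\eps n$ of a unique
$\mathbf 1_{S_c}$. We say that this center \emph{represents} $c$.

Two centers that represent the same component are within $12\eps n$ of each other, so
at most one of them is selected. A typical row of $S_c$ is more than $12\eps n$ away
from every center that represents another component. By maximality, some selected
center therefore represents $c$. A typical row of $S_c$ is within $8\eps n$ of that
center, so Step~4 assigns it correctly.\qed

\begin{thebibliography}{DKKLMS19}\small

\bibitem[ABBKS24]{ABBKS24} P.~Anderson, M.~Bafna, R.-D.~Buhai, P.~K.~Kothari and
D.~Steurer. Dimension reduction via sum-of-squares and improved clustering algorithms
for non-spherical mixtures. arXiv:2411.12438, 2024.

\bibitem[BK20]{BK20} A.~Bakshi and P.~K.~Kothari. Outlier-robust clustering of
non-spherical mixtures. arXiv:2005.02970, 2020.

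\bibitem[BS23]{BS23} R.-D.~Buhai and D.~Steurer. Beyond parallel pancakes:
quasi-polynomial time guarantees for non-spherical Gaussian mixtures. \emph{COLT},
PMLR 195:548--611, 2023. arXiv:2112.05445.

\bibitem[Das99]{Das99} S.~Dasgupta. Learning mixtures of Gaussians. \emph{FOCS}, 1999.

\bibitem[DHKK20]{DHKK20} I.~Diakonikolas, S.~B.~Hopkins, D.~Kane and S.~Karmalkar.
Robustly learning any clusterable mixture of Gaussians. arXiv:2005.06417, 2020.

\bibitem[DKKLMS19]{DKKLMS19} I.~Diakonikolas, G.~Kamath, D.~Kane, J.~Li, A.~Moitra and
A.~Stewart. Robust estimators in high dimensions without the computational
intractability. \emph{SIAM J. Comput.} 48(2):742--864, 2019.

\bibitem[DKKLP25]{DKKLP25} I.~Diakonikolas, D.~M.~Kane, S.~Karmalkar, J.~C.~H.~Lee and
T.~Pittas. On learning parallel pancakes with mostly uniform weights. \emph{ICML},
2025. arXiv:2504.15251.

\bibitem[DKKPP22]{DKKPP22} I.~Diakonikolas, D.~M.~Kane, S.~Karmalkar, A.~Pensia and
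T.~Pittas. List-decodable sparse mean estimation via difference-of-pairs filtering.
\emph{NeurIPS}, 2022.

\bibitem[DKS17]{DKS17} I.~Diakonikolas, D.~M.~Kane and A.~Stewart. Statistical query
lower bounds for robust estimation of high-dimensional Gaussians and Gaussian
mixtures. \emph{FOCS}, 2017.

\bibitem[DKS18]{DKS18} I.~Diakonikolas, D.~M.~Kane and A.~Stewart. List-decodable
robust mean estimation and learning mixtures of spherical Gaussians. \emph{STOC}, 2018.

\bibitem[HL18]{HL18} S.~B.~Hopkins and J.~Li. Mixture models, robustness, and sum of
squares proofs. \emph{STOC}, 2018.

\bibitem[IK22]{IK22} M.~Ivkov and P.~K.~Kothari. List-decodable covariance estimation.
\emph{STOC}, 2022.

\bibitem[KKK19]{KKK19} S.~Karmalkar, A.~Klivans and P.~K.~Kothari. List-decodable
linear regression. \emph{NeurIPS}, 2019.

\bibitem[KSS18]{KSS18} P.~K.~Kothari, J.~Steinhardt and D.~Steurer. Robust moment
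estimation and improved clustering via sum of squares. \emph{STOC}, 2018.

\bibitem[LL22]{LL22} A.~Liu and J.~Li. Clustering mixtures with almost optimal
separation in polynomial time. \emph{STOC}, 2022.

\bibitem[OD14]{OD14} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge
University Press, 2014.

\bibitem[RY20]{RY20} P.~Raghavendra and M.~Yau. List decodable learning via sum of
squares. \emph{SODA}, 2020.

\bibitem[ST21]{ST21} D.~Steurer and S.~Tiegel. SoS degree reduction with applications
to clustering and robust moment estimation. \emph{SODA}, 2021.

\bibitem[VW04]{VW04} S.~Vempala and G.~Wang. A spectral algorithm for learning mixture
models. \emph{J. Comput. Syst. Sci.} 68(4):841--860, 2004.

\end{thebibliography}

\appendix
\section{Clustering Refinement}\label{app:refine}

When $\Delta$ is larger than required, fitting a Gaussian to each cluster lowers the
error. We use the following result.

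\begin{fact}[Robust Gaussian learning, {\cite[Theorem 1.2]{DKKLMS19}}]\label{fact:robust}
Given $\eps',\gamma>0$ and an $\eps'$-corrupted sample of size
$\tilde\Omega(d^2\log^5(1/\gamma)/\eps'^2)$ from an arbitrary Gaussian on $\R^d$, a
polynomial-time algorithm outputs, with probability at least $1-\gamma$, a Gaussian
within total variation distance $O(\eps'\log^{3/2}(1/\eps'))$ of it.
\end{fact}

\begin{corollary}[Error for large separation]
In the setting of Theorem~\ref{thm:main}, suppose $\eps\le c_0w$ for a small enough
absolute constant $c_0$. In time $n^{O(1)}$ and with probability at least $1-3\eps$,
one can find a partition that misplaces at most
$(e^{-\Delta^2/400}+n^{-1/4})|S_c|$ uncorrupted points of each $S_c$.
\end{corollary}

\begin{proof}
Extend $(x_i)_{i\in S_c}$ to an infinite i.i.d.\ sequence. When the conclusion of
Theorem~\ref{thm:main} holds, the points indexed by $\hat S_c$ are an
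$O(c_0)$-corruption of the first $|\hat S_c|$ terms. Apply Fact~\ref{fact:robust} with
$\eps'=O(c_0)$ and $\gamma=n^{-2}$, and take a union bound over $c$ and the value of
$|\hat S_c|$. With probability at least $1-\eps$ we obtain Gaussians
$N(\hat\mu_c,\hat\Sigma_c)$ whose distance from the true components is a constant that
tends to $0$ with $c_0$. The same bound holds for all one-dimensional marginals. In
coordinates where $\Sigma=I_d$, it follows for small $c_0$ that
$\|\hat\mu_c-\mu_c\|\le1$ and that $\hat\Sigma_1$ has eigenvalues in $[1/2,2]$.

Assign each point $x$ to the $c$ that minimizes
$\|\hat\Sigma_1^{-1/2}(x-\hat\mu_c)\|$. Fix $c\ne c'$, and let
$\hat D=\|\hat\mu_{c'}-\hat\mu_c\|\ge\Delta-2$ and
$h=\hat\Sigma_1^{-1}(\hat\mu_{c'}-\hat\mu_c)$. If $x=\mu_c+g$ is assigned to $c'$, then
\[
 \ip{x-\hat\mu_c,h}\ge\tfrac12\ip{\hat\mu_{c'}-\hat\mu_c,h}\ge\hat D^2/4 .
\]
Since $\|h\|\le2\hat D$, this implies $\ip{g,h/\|h\|}\ge\hat D/8-1\ge\Delta/10$. So the
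misplaced points of $S_c$ have $g_i$ in a union of fewer than $k$ halfspaces, each of
Gaussian measure at most $e^{-\Delta^2/200}$. By the Vapnik--Chervonenkis inequality
and (R1), with probability at least $1-\eps$ the empirical measure of every halfspace
in every $S_c$ is within $O(\sqrt{(d+\ell)/(wn)})\le n^{-1/4}/k$ of its Gaussian
measure. The claim follows because $k\le e^{\Delta^2/400}$.
\end{proof}

\end{document}
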